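\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Str}{{\bf Str}}
\newcommand{\Aut}{{\bf Aut}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bS}{{\bf S}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title[Rationality of the groups of an Albert algebra]{Rationality of the structure group and the automorphism group of an Albert algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the structure group, the group of norm isometries and the automorphism group of an Albert algebra are rational varieties, over any field. Thus all groups of type $\mathrm F_4$, all strongly inner forms of type $\mathrm E_6$ and all groups of index $\mathrm E_{7,1}^{78}$ or $\mathrm E_{8,2}^{78}$ are rational, and in particular $R$-trivial. We also establish the weak Skolem--Noether property for isotopic embeddings of cubic \'etale algebras into Albert algebras.
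\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to solve the rationality problem for the groups of type $\mathrm E_6$ and $\mathrm F_4$ that are attached to an Albert algebra.

A connected reductive group over a field $K$ is \emph{rational} if its function field is purely transcendental over $K$. It is \emph{$R$-trivial} if, over every field extension of $K$, all its rational points are $R$-equivalent. Rational groups are $R$-trivial. Split groups and groups of rank at most $2$ are rational, but there are simple groups which are not even $R$-trivial; see \cite{Vo,Me,ChPl}.

Let $A$ be an Albert algebra over $K$. Alsaody, Chernousov and Pianzola \cite{ACP1}, and independently Thakur \cite{T1}, proved that the structure group $\Str(A)$ is $R$-trivial. This settled the Tits--Weiss conjecture, as well as the Kneser--Tits conjecture for the indices $\mathrm E_{7,1}^{78}$ and $\mathrm E_{8,2}^{78}$. By a theorem of Gille \cite{Gi} it also implies that $\Str(A)$ is retract rational. It does not give rationality, or even stable rationality.

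Less was known about the subgroups of $\Str(A)$. Its derived group is $R$-trivial when $A$ is a first Tits construction \cite{T5}, and in general its group of $R$-equivalence classes was shown to be abelian in \cite{ACP1}. The groups of type $\mathrm F_4$ are the groups $\Aut(A)$. They are $R$-trivial for first Tits constructions \cite{ACP2,T3} and for certain isotopes of other algebras \cite{T4}. To our knowledge, the $R$-triviality of an arbitrary group of type $\mathrm F_4$, listed as an open question in \cite{ACP2}, has remained open.

We prove the following.

\smallskip

\noindent
{\bf Theorem.} {\it Let $A$ be an Albert algebra over an arbitrary field $K$. The following groups are rational over $K$:
\begin{enumerate}
\item the structure group $\Str(A)$, its derived group, and the adjoint group $\Str(A)/\Gm$;
\item the automorphism group $\Aut(A)$;
\item for every cubic \'etale subalgebra $L\subset A$, the group $\Aut(A/L)$, of type $\mathrm D_4$, of automorphisms fixing $L$ pointwise.
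\end{enumerate}}

\smallskip

We begin with (3). A general automorphism of $A$ fixes a cubic subalgebra $F$. We let the automorphism vary in a general coset of $\Aut(A/L)$. The automorphisms with a given $F$ then form a trivial torsor under a group of type $\mathrm A_2$. The elements of the various $F$ sweep out an intersection of two quadrics, which is rational by the classical projection from a linear subspace. Part (2) follows quickly.

For (1) we use the Cayley plane, in which an isotopic embedding $L\to A$ is a triangle. Given two triangles in general position, the intersection points of corresponding sides form a third triangle, inscribed in both. This construction shows that any two isotopic embeddings of $L$ are weakly equivalent (Theorem~\ref{SN}). It answers, for Albert algebras, a question of Garibaldi and Petersson \cite[(4.1.3)]{GP}, who treated isomorphic embeddings; the question is raised again in \cite{ACP1}. As a consequence, $\Str(A)$ is birational to the product of an affine space and the stabilizer of a triangle. We then parametrize this stabilizer when $L$ is cyclic.

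Two ideas are taken from \cite{ACP1,T1}. The first is to work in the $9$-dimensional subalgebra generated by two cubic subalgebras. The second is that an element acting nontrivially on a cyclic cubic subfield stabilizes a $9$-dimensional subalgebra. Besides the basic theory, we rely on the Skolem--Noether theorem for $9$-dimensional subalgebras and on Thakur's cyclicity theorem (Theorems~\ref{PST} and~\ref{cyclic}). The $R$-triviality results quoted above are not used.

\subsection*{Convention} The characteristic of $K$ is arbitrary. Over a finite field the groups in (1) and (2) are split, and those in (3) are quasi-split and simply connected. All of them are then rational by the Bruhat decomposition. So we assume that $K$ is infinite unless we say otherwise. We write $K^{sep}$ and $\overline K$ for a separable and an algebraic closure. The letters $(i,j,m)$ denote a cyclic permutation of $(1,2,3)$.

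\section{Preliminaries}

The facts about Albert algebras that we recall without proof are standard; see \cite{GPR}, and also \cite{KMRT} in good characteristic.

\subsection{Albert Algebras}
An Albert algebra $A$ has a cubic norm $N$, a quadratic adjoint $x\mapsto x^\sharp$ with bilinearization $x\times y$, and a nondegenerate symmetric trace form $T$. The trilinear form $T(x\times y,z)$ is symmetric, and $U_xy=T(x,y)x-x^\sharp\times y$. A \emph{subalgebra} is a subspace which contains $1$ and is stable under $\sharp$. We write $\langle\,\cdot\,\rangle$ for the subalgebra generated by a set; its formation commutes with field extensions. The subalgebra $\langle y\rangle$ is spanned by $1,y,y^\sharp$.

The structure group $\Str(A)$ is the connected reductive group, of dimension $79$, of similarities of $N$. Let $\nu:\Str(A)\to\Gm$ be the multiplier, and put
\[
\bG=\ker\nu,\qquad \overline{\bG}=\Str(A)/\Gm,\qquad \bH=\Aut(A).
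\]
The group $\bG$ is the derived group of $\Str(A)$ and is simply connected of type $\mathrm E_6$, and $\overline{\bG}$ is its adjoint group. The group $\bH$, of type $\mathrm F_4$ and dimension $52$, is the stabilizer of $1$ in $\Str(A)$. The map $g\mapsto g(1)$ makes $\Str(A)$ an $\bH$-torsor over the open set $\{N\neq0\}$. Let $s^*$ denote the transpose of $s\in\Str(A)$ with respect to $T$. Then $s^*\in\Str(A)$, $\nu(s^*)=\nu(s)$, and
\begin{equation}\label{adjoint}
(sx)^\sharp=\nu(s)(s^*)^{-1}x^\sharp .
\end{equation}

For $p\in A^\times$ we denote by $A^{[p]}$ the isotope of $A$ whose unit is $p$. It is an Albert algebra with norm $N(p)^{-1}N$ and adjoint $x\mapsto N(p)^{-1}U_px^\sharp$, and it has the same structure group as $A$. Every $s\in\Str(A)(K)$ is an isomorphism $A^{[p]}\to A^{[s(p)]}$.

\subsection{Cubic Subalgebras and Subgroups of Type $\mathrm D_4$}\label{D4}
Let $L\subset A$ be a cubic \'etale subalgebra. Over $K^{sep}$ it is spanned by three primitive idempotents $e_1,e_2,e_3$, with $e_i^\sharp=0$ and $e_j\times e_m=e_i$. There is a Peirce decomposition $L^\perp=V_1\oplus V_2\oplus V_3$, and
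\begin{equation}\label{side}
e_i\times A= K^{sep}e_j\oplus K^{sep}e_m\oplus V_i .
\end{equation}
The group $\bG^L:=\Aut(A/L)$ is a form of ${\bf Spin}_8$, of dimension $28$. It acts on the $V_i$ by its three $8$-dimensional representations.

For $t\in L^\times$ put $\tau(t)=N(t)U_t^{-1}$. If $t=\sum t_ie_i$, then $\tau(t)$ is multiplication by $t_i$ on $V_i$, and by $N(t)t^{-2}$ on $L$. So $\tau$ is an isomorphism from $R_{L/K}(\Gm)$ onto a torus $\bS^L\subset\Str(A)$ that commutes with $\bG^L$. We have
\begin{equation}\label{tau}
\nu(\tau(t))=N(t),\qquad \tau(\lambda)=\lambda\,\mathrm{Id}\ \text{ for a scalar }\lambda .
\end{equation}
Let $\bP^L=\bS^L\cdot\bG^L$. This is a smooth connected group of dimension $31$. The map $t\mapsto N(t)t^{-2}$ is an isogeny. Hence the points of $\bP^L$ over a field are the points of $\Str(A)$ which, over a separable closure, stabilize each of the three lines spanned by the $e_i$. We put $\overline{\bP}{}^L=\bP^L/\Gm$.

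We call $L$ \emph{cyclic} if it has a $K$-automorphism that permutes the $e_i$ cyclically. An Albert algebra which is not a division algebra is reduced, and so contains the cyclic algebra $K\times K\times K$. For division algebras we have the following result.

\begin{theorem}[Thakur \cite{T2}]\label{cyclic}
Every Albert division algebra, over a field of any characteristic, has an isotope containing a cyclic cubic field extension of the base field.
\end{theorem}

\subsection{$9$-dimensional Subalgebras}\label{nine}
We say that a subalgebra $J\subset A$ is \emph{of type $\mathrm A_2$} if over $\overline K$ it is isomorphic to the Jordan algebra $M_3^+$ of $3\times3$ matrices. Then $J=B_\sigma^+$ is the algebra of symmetric elements of an Azumaya algebra $B$ of degree $3$ over a quadratic \'etale $K$-algebra $E$, with respect to an involution $\sigma$ of the second kind. For $b\in B^\times$ we put
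\[
\varphi_b:J\longrightarrow J,\qquad x\mapsto bx\sigma(b).
\]

The next theorem is due to Parimala, Sridharan and Thakur in characteristic different from $2$ and $3$, and to Petersson in general.

\begin{theorem}[\cite{PST,Pe}]\label{PST}
Every isomorphism between two subalgebras of type $\mathrm A_2$ of an Albert algebra $A$ over a field extends to an automorphism of $A$.
\end{theorem}

The split Albert algebra has the \emph{standard model} $M_3\oplus M_3\oplus M_3$, with unit $(1,0,0)$ and norm
\[
\det x_0+\det x_1+\det x_2-\operatorname{tr}(x_0x_1x_2).
\]
The first summand is the subalgebra $M_3^+$. On it, $\sharp$ is the adjugate and $T(x,y)=\operatorname{tr}(xy)$. The group ${\bf SL}_3^3$ acts by isometries:
\[
(a,b,d)\cdot(x_0,x_1,x_2)=(ax_0b^{-1},\,bx_1d^{-1},\,dx_2a^{-1}).
\]
The automorphisms fixing the first summand pointwise are the elements $(1,1,d)$.

Let $J$ be of type $\mathrm A_2$. By Theorem~\ref{PST}, over a separably closed field we may identify $A$ with the standard model so that $J$ is the first summand. If a cubic \'etale subalgebra $L\subset J$ is given, we may arrange that $e_i$ is the matrix unit $E_{ii}$. We may also arrange that $B=M_3\times M_3^{\rm op}$, with $\varphi_{(b_1,b_2)}(x)=b_1xb_2$. In particular, the group $\Aut(A/J)$ of automorphisms fixing $J$ pointwise is a form of ${\bf SL}_3$.

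Now let $L\subset A$ be any cubic \'etale subalgebra. For $y\in A$ let $v=v_1+v_2+v_3$ be the component of $y$ in $L^\perp$. Put $q_i=-T(v_i^\sharp,e_i)$ and
\[
\delta_L(y)=q_1q_2q_3\bigl(N(v)^2-4q_1q_2q_3\bigr).
\]
This is a polynomial function on $A$, defined over $K$. The following lemma is well known; compare \cite{PR}.

\begin{lemma}\label{generate}
The polynomial $\delta_L$ is nonzero. If $\delta_L(y)\neq0$, then $\langle L,y\rangle$ is of type $\mathrm A_2$.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed. Then $\langle L,y\rangle=\langle L,v_1,v_2,v_3\rangle$. Suppose that $q_1q_2\ne0$. After rescaling $v_1$ and $v_2$ we have $q_1=q_2=1$. Jacobson's coordinatization theorem identifies $A$ with ${\rm Her}_3(C)$, for an octonion algebra $C$, in such a way that $L$ is the diagonal, $v_1=1[23]$, $v_2=1[31]$ and $v_3=c[12]$. Then
\[
\delta_L(y)=n_C(c)\bigl(t_C(c)^2-4n_C(c)\bigr),
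\]
which is nonzero for general $c$. When it is nonzero, $K[c]\simeq K\times K$ and $\langle L,y\rangle={\rm Her}_3(K[c])\simeq M_3^+$.
\end{proof}

Thus every $L$ lies in a subalgebra of type $\mathrm A_2$, and can be taken to be the diagonal in the standard model. For $y$ in the first summand of that model,
\begin{equation}\label{delta}
\begin{gathered}
\delta_L(y)=y_+y_-(y_+-y_-)^2,\\
\text{where } y_+=y_{12}y_{23}y_{31},\quad y_-=y_{21}y_{32}y_{13}.
\end{gathered}
\end{equation}

\subsection{Rationality}\label{rat}
We shall use the following facts.
\begin{enumerate}
\item[(a)] The $K$-points of a connected reductive group are Zariski dense \cite[18.3]{Bo}.
\item[(b)] Tori of dimension $2$ are rational \cite{Vo}. Since the variety of maximal tori of a reductive group is rational \cite[XIV, 6.1]{SGA3}, reductive groups of rank $2$ are rational. This applies to $\Aut(A/J)$ for $J$ of type $\mathrm A_2$.
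\item[(c)] Torsors over a field under a quasi-trivial torus are trivial (Hilbert's Theorem 90). In particular, points of $\overline{\bG}$ over a field lift to $\Str(A)$ over that field.
\end{enumerate}

If $x$ is a point of a $k$-variety $X$ with values in a field $\Omega\supset k$, then $k(x)\subset\Omega$ denotes its field of definition. We have $\trdeg_k k(x)\le\dim X$. If $X$ is integral and equality holds, then $x$ is generic, that is, $k(x)\simeq k(X)$. For a subspace $W\subset A_\Omega$, we write $K(W)$ for the field of definition of the corresponding point of the Grassmannian. We omit subscripts indicating scalar extension when no confusion can arise.

\section{The Automorphism Group of an Albert Algebra}

In this section we prove parts (2) and (3) of the Theorem.

\subsection{Fixed Subalgebras}
For $g\in\bH$, the space $A^g$ of fixed vectors is a subalgebra. Let $L\subset A$ be a cubic \'etale subalgebra. A maximal torus of $\bG^L$ is maximal in $\bH$, and its weights on $L^\perp$ are nonzero. So a general element of this torus has fixed algebra $L$. The conjugates of such elements contain a dense open subset of $\bH$. It follows that $A^g$ is cubic \'etale for general $g$, and that $\dim A^g\geq3$ for all $g$. Therefore
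\[
\bH^{\rm reg}=\{g\in\bH\mid \dim A^g=3\}
\]
is a dense open subset of $\bH$, over which the $A^g$ form a vector bundle.

\begin{lemma}\label{coset}
There is $h\in\bH^{\rm reg}(K)$ with the following property. Let $g$ be the generic point of the coset $h\bG^L$, and let $y$ be the generic point of $A^g$. Then $g\in\bH^{\rm reg}$, and
\begin{enumerate}
\item[(i)] $1,y,y^\sharp$ is a basis of $A^g$;
\item[(ii)] $\delta_L(y)\neq0$;
\item[(iii)] the pairing $(f,l)\mapsto T(y\times f,\,l-h(l))$ on $A^h\times L$ has rank $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the variety
\[
Z=\{(h,g,y)\in\bH^{\rm reg}\times\bH^{\rm reg}\times A\mid h^{-1}g\in\bG^L,\ g(y)=y\}.
\]
It is a vector bundle over a nonempty open subset of $\bH\times\bG^L$, so it is geometrically irreducible. The rank in (iii) is at most $2$, because $h(1)=1$. Hence (i)--(iii) are open conditions on $Z$. We check that each of them holds at some $\overline K$-point.

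For (i) and (ii), choose $y$ with $\delta_L(y)\ne0$ such that $\langle y\rangle$ is cubic \'etale. Take for $g=h$ a general element of a maximal torus of $\Aut(A/\langle y\rangle)$.

For (iii), we use the standard model with $L$ diagonal. Choose distinct scalars $t_1,t_2,t_3$ with product $1$, and $d\in{\bf SL}_3(\overline K)$ with $d^3-1$ invertible. Put
\[
c=E_{23}+E_{31}+E_{12},\qquad c'=t_1E_{23}+t_2E_{31}+t_3E_{12},
\]
and let $h=(c,c,d)$ and $g=(c',c',d)$. These are automorphisms, and they agree on $L$. Since $c^3=c'^3=1$, they fix no nonzero vector in the last two summands. Thus $A^h$ and $A^g$ are the centralizers of $c$ and $c'$ in $M_3$, and have dimension $3$.

Let $y=c'+c'^{-1}$. For matrices $y$ and $f$ with zero diagonal we have $(y\times f)_{ii}=-y_{jm}f_{mj}-y_{mj}f_{jm}$. So for $x=\sum\lambda_ie_i$,
\[
T(y\times c^{-1},x)=-\sum t_i\lambda_i,\qquad T(y\times c,x)=-\sum t_i^{-1}\lambda_i .
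\]
The space $(1-h)L$ is given by $\sum\lambda_i=0$. The vectors $(1,1,1)$, $(t_i)$ and $(t_i^{-1})$ are linearly independent, by Vandermonde's determinant. This proves (iii) at the point $(h,g,y)$.

Hence (i)--(iii) define a dense open subset $Z'\subset Z$. Its image in $\bH$ is open and dense, so it contains a $K$-point $h$. The fibre of $Z$ over $h$ is irreducible and meets $Z'$, so its generic point lies in $Z'$.
\end{proof}

\subsection{Rationality of $\bG^L$}

\begin{theorem}\label{thmD4}
For every cubic \'etale subalgebra $L\subset A$, the group $\bG^L$ is rational.
\end{theorem}

\begin{proof}
Let $h$ and $g$ be as in Lemma~\ref{coset}. The field $\Omega=K(g)$ is isomorphic to $K(\bG^L)$, and has transcendence degree $28$ over $K$. Let $k=K(A^g)\subset\Omega$. Then $A^g=F\otimes_k\Omega$ for a $3$-dimensional subalgebra $F\subset A_k$.

Write the generic point of $A^g$ as $y=z_1f_1+z_2f_2+z_3f_3$, where $(f_i)$ is a $k$-basis of $F$ and the $z_i$ are independent variables over $\Omega$. By (i), the space $A^g$ is defined over $K(y)$. Hence $k\subset K(y)$, and
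\begin{equation}\label{Ky}
K(y)=k(z_1,z_2,z_3).
\end{equation}

\smallskip

\noindent
{\it Step $1$: $\Omega$ is generated over $k$ by a point of a rational $k$-variety of dimension $8$.}
Consider the subalgebras $J=\langle L,F\rangle$ and $J'=\langle h(L),F\rangle$ of $A_k$. After a field extension $J$ becomes $\langle L,y\rangle$. So $J$ is of type $\mathrm A_2$, by (ii) and Lemma~\ref{generate}.

The automorphism $g$ agrees with $h$ on $L$, and is the identity on $F$. The elements $x\in J$ with $g(x)\in A_k$ form a $k$-subalgebra containing $L$ and $F$, so they make up all of $J$. Thus $g$ restricts to a $k$-isomorphism $J\to J'$. By Theorem~\ref{PST} this isomorphism extends to some $g_0\in\bH(k)$. Then $u=g_0^{-1}g$ is an $\Omega$-point of $\Aut(A_k/J)$, and $\Omega=k(u)$. This group is rational of dimension $8$, by \ref{rat}(b).

\smallskip

\noindent
{\it Step $2$: $K(y)$ is generated over $K$ by $23$ elements.}
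Let $D=(1-h)L\subset A$. It has dimension $2$, by (iii). If $x\in A^g$ and $l\in L$, then
\[
T(x,h(l))=T(g(x),g(l))=T(x,l).
\]
Hence $A^g\subset D^\perp$, and in the same way $A^h\subset D^\perp$. Choose a decomposition $D^\perp=A^h\oplus W$ over $K$, so that $\dim W=22$. Write $y=f+w$ accordingly.

Both $y^\sharp\in A^g$ and $f^\sharp\in A^h$ are orthogonal to $D$. Expanding $y^\sharp$, we get
\begin{equation}\label{linear}
T(w\times f,x)=-T(w^\sharp,x)\qquad\text{for all }x\in D.
\end{equation}
This is a system of linear equations for $f\in A^h$, with coefficients in $K(w)$. For $f'\in A^h$ and $x\in D$ we have $T(w\times f',x)=T(y\times f',x)$, since $f\times f'\in A^h$. So the system has rank $2$, by (iii). It has a solution, so its solutions form an affine line defined over $K(w)$. Therefore $K(y)=K(w,f)$ is generated by the $22$ coordinates of $w$ and one further element.

\smallskip

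\noindent
{\it Step $3$: conclusion.}
Step 1 gives $\trdeg_Kk\ge20$, while Step 2 and \eqref{Ky} give $\trdeg_Kk\le20$. So $\trdeg_K k=20$. It follows that the $23$ generators of $K(y)$ are algebraically independent, and that $u$ is a generic point of $\Aut(A_k/J)$. Thus $k(z_1,z_2,z_3)$ is purely transcendental over $K$, and
\[
\Omega\simeq k(z_1,\dots,z_8)=k(z_1,z_2,z_3)(z_4,\dots,z_8)
\]
is purely transcendental over $K$ as well.
\end{proof}

\subsection{Rationality of $\Aut(A)$}

\begin{theorem}\label{thmF4}
The group $\bH=\Aut(A)$ is rational.
\end{theorem}

\begin{proof}
Let $g$ be the generic point of $\bH$, and put $\Omega=K(g)$ and $k=K(A^g)$. Then $A^g=F\otimes_k\Omega$ for a cubic \'etale subalgebra $F\subset A_k$.

Choose a $K$-linear map $\pi:A\to K^3$ that induces a bijection $F\to k^3$; a suitable coordinate projection will do. The generators of $F$ form a nonempty open subset of $F$, and $K^3$ is dense in $k^3$. So $F$ has a generator $y$ with $\pi(y)\in K^3$. Then $k=K(y)$, and $y$ lies in an affine $K$-space of dimension $24$, namely a fibre of $\pi$.

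On the other hand $\Omega=k(g)$, and $g$ is a point of the $28$-dimensional $k$-group $\Aut(A_k/F)$. Since $\trdeg_K\Omega=52=24+28$, the point $y$ is generic over $K$, and $g$ is generic over $k$. So $k/K$ is purely transcendental. By Theorem~\ref{thmD4}, applied over $k$, so is $\Omega/k$.
\end{proof}

\section{The Weak Skolem--Noether Property for Isotopic Embeddings}

Let $L$ be a cubic \'etale $K$-algebra. An \emph{isotopic embedding} $e:L\to A$ is an embedding of unital Jordan algebras $L\to A^{[p]}$, where $p=e(1)\in A^\times$. For any linear map $e:L\to A$, we denote by $e_1,e_2,e_3$ the images of the primitive idempotents of $L\otimes K^{sep}$.

\begin{lemma}\label{triangle}
A linear map $e:L\to A$ is an isotopic embedding if and only if $e_i^\sharp=0$ for all $i$ and $N(e(1))\neq0$.
\end{lemma}

\begin{proof}
The conditions are clearly necessary. For the converse we pass to an isotope and assume that $e(1)=1$. Then $1=1^\sharp=\sum e_j\times e_m$. Since $T(e_i,e_i\times x)=2T(e_i^\sharp,x)=0$, we obtain
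\[
T(e_i,1)=T(e_1,e_2\times e_3)=N(1)=1.
\]
Hence $e_i\times1=1-e_i$. But also $e_i\times 1=e_i\times e_j+e_i\times e_m=1-e_j\times e_m$. So $e_j\times e_m=e_i$ and $T(e_i,e_j)=0$ for $i\neq j$. Thus $e$ is injective, and it preserves units and adjoints.
\end{proof}

Two isotopic embeddings $e,f:L\to A$ are \emph{weakly equivalent}, written $e\sim f$, if there are $s\in\Str(A)(K)$ and $w\in L^\times$ such that $f(l)=s(e(wl))$ for all $l\in L$. It amounts to the same to ask that some $s\in\Str(A)(K)$ map the line spanned by $e_i$ to the line spanned by $f_i$, for each $i$. One may always take $w$ of norm $1$. Indeed, multiplication by $N(w)w^{-2}$ is induced by $\tau(w)$, formed in $A^{[e(1)]}$, and $w^3/N(w)$ has norm $1$.

We first treat embeddings into a subalgebra of type $\mathrm A_2$. The next lemma is essentially \cite[Proposition 7.2.4]{GP}. We include a short deduction from Theorem~\ref{PST}.

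\begin{lemma}\label{extend}
Let $J=B_\sigma^+\subset A$ be of type $\mathrm A_2$. For every $b\in B^\times$, the map $\varphi_b$ extends to an element of $\Str(A)(K)$.
\end{lemma}

\begin{proof}
The elements $b$ for which $\varphi_b$ extends form a subgroup $\Gamma\subset B^\times$. It contains $E^\times$, which acts by scalars, and $J^\times$, which acts by $U$-operators.

Next, $\Gamma$ contains all elements of reduced norm $1$. To see this, pass to the standard model over $K^{sep}$. On pairs of matrices of determinant $1$, the homomorphism $(b_1,b_2)\mapsto(b_1,b_2^{-1},1)$ lifts $\varphi$ to $\Str(A)(K^{sep})$, and its image centralizes $\Aut(A/J)(K^{sep})$. Two lifts with these properties differ by a homomorphism from a perfect group to the centre of $\Aut(A/J)(K^{sep})$, so they coincide. Hence the lift is Galois equivariant, as required.

It follows that $\Gamma$ is normal and $B^\times/\Gamma$ is abelian. This quotient is killed by $3$, because ${\rm Nrd}(b)^{-1}b^3$ has reduced norm $1$.

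Write $E=K\oplus K\theta$, so that $B=J\oplus\theta J$. Let $b=x+\theta x'\in B^\times$ with $x\in J^\times$ and $x'\in J$. Expanding both sides shows that
\[
bx^{-1}\sigma(b)=\sigma(b)x^{-1}b.
\]
So for $u=\sigma(b)^{-1}b$, the map $\varphi_u$ fixes $p=x^{-1}$. It is therefore an automorphism of $J^{[p]}$, which is a subalgebra of type $\mathrm A_2$ of $A^{[p]}$. By Theorem~\ref{PST}, $u\in\Gamma$. As $\sigma(b)b\in J^\times$ also lies in $\Gamma$, we get $b^2\in\Gamma$, and hence $b\in\Gamma$. The elements $b$ just considered form a dense open subset of $B^\times$, so they generate $B^\times$.
\end{proof}

\begin{lemma}\label{inJ}
Let $L\subset J=B^+_\sigma\subset A$, with $J$ of type $\mathrm A_2$, and let $e:L\to A$ be the inclusion. Let $f:L\to A$ be an isotopic embedding with image in $J$. Then there is $b\in B^\times$ such that $\varphi_b(e_i)$ is proportional to $f_i$ for each $i$. In particular, $e\sim f$.
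\end{lemma}

\begin{proof}
In the standard model over $K^{sep}$, the $f_i$ are matrices of rank $1$ with invertible sum. So $f_i=b_1E_{ii}b_2$ for some invertible matrices $b_1,b_2$. The set of all $b\in(B\otimes K^{sep})^\times$ with the required property is thus nonempty. It is Galois stable, and it is a coset of the group $(L\otimes E\otimes K^{sep})^\times$ of pairs of invertible diagonal matrices. By Hilbert's Theorem 90 it contains an element of $B^\times$. The last assertion follows from Lemma~\ref{extend}.
\end{proof}

\begin{theorem}\label{SN}
Let $A$ be an Albert algebra and $L$ a cubic \'etale algebra over an arbitrary field $K$. Then any two isotopic embeddings $L\to A$ are weakly equivalent.
\end{theorem}

\begin{proof}
Over $\overline K$, every Albert algebra with an embedding of $L$ is isomorphic to the standard model with its diagonal. So $\Str(A)(\overline K)$ acts transitively on the isotopic embeddings defined over $\overline K$. If $K$ is finite, the theorem follows from Lang's theorem, applied to the connected group $\bP^L$ of an isotope. Assume from now on that $K$ is infinite.

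Given isotopic embeddings $e$ and $f$, define a linear map $e*f:L\to A$ by
\[
(e*f)_i=(e_j\times e_m)\times(f_j\times f_m).
\]
The formula is Galois equivariant, so $e*f$ is defined over $K$ if $e$ and $f$ are. Clearly $e*f=f*e$, and \eqref{adjoint} gives
\begin{equation}\label{equiv}
(se)*(sf)=\nu(s)\,s(e*f)\qquad\text{for }s\in\Str(A)(\overline K).
\end{equation}
The identity
\[
(x\times x')^\sharp+x^\sharp\times x'^\sharp=T(x^\sharp,x')x'+T(x,x'^\sharp)x
\]
shows that $x^\sharp=x'^\sharp=0$ implies $(x\times x')^\sharp=0$. Hence $(e*f)_i^\sharp=0$.

Call the ordered pair $(e,f)$ \emph{good} if $e*f$ is an isotopic embedding, and the images of $e$ and $e*f$ generate a subalgebra of type $\mathrm A_2$ of $A^{[e(1)]}$. By \eqref{equiv}, this property is invariant under the diagonal action of $\Str(A)(\overline K)$. If $(e,f)$ is good and defined over $K$, then $e\sim e*f$, by Lemma~\ref{inJ} applied to $A^{[e(1)]}$.

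\smallskip

\noindent
{\it Claim: for every $e$, there is a dense open subset $O\subset\Str(A)_{\overline K}$ such that $(e,se)$ is good for all $s\in O(\overline K)$.}

\smallskip

By transitivity we may assume that $e$ is the inclusion of the diagonal $L$ in the standard model. Put $f=se$ and $y=(e*f)(1)$. By \eqref{side}, $(e*f)_i=e_i\times(f_j\times f_m)$ lies in $L\oplus V_i$. Its component in $V_i$ is therefore that of $y$. So $L$ and the image of $e*f$ generate $\langle L,y\rangle$. By Lemmas~\ref{generate} and~\ref{triangle}, the pair $(e,f)$ is good if
\begin{equation}\label{open}
N(y)\,\delta_L(y)\neq0 .
\end{equation}
This is an open condition on $s$. It remains to find one isotopic embedding $f$ that satisfies it.

Take $f_i=a_ib_i^t\in M_3$, where $(a_i)$ and $(b_i)$ are bases of the space of column vectors. Let $\wedge$ be the vector product, and $(\epsilon_i)$ the standard basis. In $M_3$ we have $(ab^t)\times(a'b'^t)=(b\wedge b')(a\wedge a')^t$. It follows that $(e*f)_i=\alpha_i\beta_i^t$, where
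\[
\alpha_i=\epsilon_i\wedge(a_j\wedge a_m),\qquad \beta_i=\epsilon_i\wedge(b_j\wedge b_m).
\]
Let $\alpha$ and $\beta$ be the matrices with these columns, so that $y=\alpha\beta^t$. As $(a_i)$ runs over all bases, so does $(a_j\wedge a_m)$. Hence $(\alpha,\beta)$ runs over a dense set of pairs of matrices with zero diagonal. In the notation of \eqref{delta},
\[
y_+=\alpha_{13}\alpha_{21}\alpha_{32}\,\beta_{12}\beta_{23}\beta_{31},\qquad
y_-=\alpha_{12}\alpha_{23}\alpha_{31}\,\beta_{13}\beta_{21}\beta_{32}.
\]
These are distinct monomials, and $N(y)=\det\alpha\det\beta$. So \eqref{open} holds for general $\alpha$ and $\beta$. This proves the claim.

\smallskip

Now let $e$ and $f$ be defined over $K$, and write $f=s_0e$ with $s_0\in\Str(A)(\overline K)$. By density there is $s\in\Str(A)(K)$ with $ss_0\in O\cap O^{-1}$. Then $(e,sf)$ is good. So is $(sf,e)$, which is a translate of $(e,(ss_0)^{-1}e)$. Therefore
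\[
e\sim e*(sf)=(sf)*e\sim sf\sim f. \qedhere
\]
\end{proof}

\section{Reduction to $\mathrm D_4$}

Let $L\subset A$ be a cubic \'etale subalgebra, and let $e:L\to A$ be the inclusion. We first show that $\overline{\bG}$ is stably birational to $\overline{\bP}{}^L$. We then study the latter group when $L$ is cyclic.

\begin{proposition}\label{reduction}
The variety $\overline{\bG}$ is birational over $K$ to $\overline{\bP}{}^L\times\mathbb A^{48}$.
\end{proposition}

\begin{proof}
Let $X\subset\mathbb P(A)$ be the variety of lines spanned by nonzero elements $x$ with $x^\sharp=0$. It is a projective homogeneous variety of dimension $16$ under $\Str(A)$, a form of the Cayley plane. Put $Y=R_{L/K}(X_L)$.

For a field $k\supset K$, a point of $Y(k)$ is a Galois equivariant triple of points of $X(k^{sep})$, indexed by the primitive idempotents of $L\otimes k^{sep}$. An isotopic embedding $f$ over $k$ thus defines a point $[f]\in Y(k)$. Conversely, since $L\otimes k$ is a product of fields, every point of $Y(k)$ comes from a $k$-linear map $f:L_k\to A_k$ with $f_i\neq0$ and $f_i^\sharp=0$. This map is unique up to multiplication by $L_k^\times$.

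The point $[e]$ shows that $X(L)\ne\emptyset$. By the Bruhat decomposition, $X$ is rational over each factor of $L$. So $Y$ is rational over $K$, of dimension $48$.

Let $\bar g$ be the generic point of $\overline{\bG}$, and let $g$ be a lift to $\Str(A)$ over $\Omega=K(\bar g)$. Put $x=[ge]\in Y(\Omega)$ and $k=K(x)$. Represent $x$ by a map $f$ defined over $k$. Over $\Omega$ it differs from $ge$ by multiplication by an element of $L_\Omega^\times$, so it is an isotopic embedding. By Theorem~\ref{SN} there is $s\in\Str(A)(k)$ with $[se]=x$. Then $s^{-1}g\in\bP^L(\Omega)$, and its image $\bar p$ in $\overline{\bP}{}^L$ satisfies $\Omega=k(\bar p)$.

Since $\dim\overline{\bG}=78=48+30$, the point $x$ is generic over $K$ and $\bar p$ is generic over $k$. Hence $\Omega\simeq K(Y\times\overline{\bP}{}^L)$.
\end{proof}

\begin{proposition}\label{Pcyclic}
If $L$ is cyclic, then $\overline{\bP}{}^L$ is rational.
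\end{proposition}

\begin{proof}
Let $\rho$ be an automorphism of $L$ permuting the $e_i$ cyclically. By Theorem~\ref{SN}, some $r\in\Str(A)(K)$ permutes the lines spanned by the $e_i$ as $\rho$ does. The coset $r\bP^L$ consists of all elements that induce this permutation. Its image $C\subset\overline{\bG}$ is isomorphic to $\overline{\bP}{}^L$, and has dimension $30$. It suffices to construct a point of $C$ whose field of definition is purely transcendental of degree $30$ over $K$. We build this field as a tower $K\subset k_1\subset k_2\subset k_3$.

\smallskip

\noindent
{\it The field $k_1$.} Choose $y_0\in A$ with $\delta_L(y_0)\neq0$, and a complement $W$ of $J_0=\langle L,y_0\rangle$ in $A$. Let $y$ be the generic point of the affine space $y_0+W$, of dimension $18$, and put $k_1=K(y)$. By Lemma~\ref{generate}, $J=\langle L,y\rangle\subset A_{k_1}$ is of type $\mathrm A_2$.

The algebra $J_0$ has a basis consisting of nine polynomial expressions in $y_0$ and elements of $L$. The same expressions in $y$ are linearly independent modulo $W$, as one sees by specializing $y$ to $y_0$. So $J\cap W_{k_1}=0$, and $y$ is the only element of $J$ in $y_0+W_{k_1}$. Therefore
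\begin{equation}\label{KJ}
K(J)=k_1 .
\end{equation}

\noindent
{\it The field $k_2$.} Write $J=B^+_\sigma$, and let $E/k_1$ be the centre of $B$. By Lemma~\ref{inJ} there is $b\in B^\times$ such that $\varphi_b$ permutes the lines spanned by the $e_i$ as $\rho$ does. Consider the $4$-dimensional torus
\[
\Theta=R_{L\otimes E/k_1}(\Gm)/R_{E/k_1}(\Gm).
\]
It is open in $R_{E/k_1}(\mathbb P^2)$, hence rational over $k_1$. The map $z\mapsto\varphi_z$ induces a homomorphism $\Theta\to{\bf PGL}(J)$, which is a closed immersion. Indeed, in the standard model a pair $z=(z',z'')$ of diagonal matrices multiplies the matrix unit $E_{ab}$ by $z'_az''_b$, and the ratios of these characters generate the character group of $\Theta$.

Let $\bar z$ be the generic point of $\Theta$, and put $k_2=k_1(\bar z)$. Lift $\bar z$ to $z\in(L\otimes_K E\otimes_{k_1} k_2)^\times$, using Hilbert's Theorem 90. By Lemma~\ref{extend}, $\varphi_{bz}$ extends to some $s\in\Str(A)(k_2)$. Since $\varphi_z$ stabilizes the lines spanned by the $e_i$, we have $s\in r\bP^L$.

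\smallskip

\noindent
{\it The field $k_3$.} Let $u$ be the generic point of the $k_2$-group $\Aut(A/J)$, and put $k_3=k_2(u)$. By \ref{rat}(b), the field $k_3$ is purely transcendental over $K$, of degree $18+4+8=30$. The element $g=su$ lies in $r\bP^L$. Let $\bar g\in C(k_3)$ be its image. We shall show that $K(\bar g)=k_3$.

\smallskip

The main point is that $J$ can be recovered from $g$:
\begin{equation}\label{recover}
J=\ker\bigl(g^3-\nu(g)\bigr).
\end{equation}
To check this, use the standard model over $\overline{k_2}$. There $\varphi_{bz}$ has the form $x\mapsto\lambda a_1xa_2^{-1}$, where $\lambda$ is a scalar and $a_1,a_2\in{\bf SL}_3$ are monomial matrices whose underlying permutation is a $3$-cycle. Such matrices satisfy $a_1^3=a_2^3=1$. Two extensions of $\varphi_{bz}$ differ by an element of $\Aut(A/J)$. So $g=\lambda\,(a_1,a_2,d)$, where $d$ is a generic point of ${\bf SL}_3$ over $\overline{k_2}$. Then $\nu(g)=\lambda^3$ and $g^3=\lambda^3(1,1,d^3)$. As $d^3-1$ is invertible, \eqref{recover} follows.

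Let $g'$ be a lift of $\bar g$ to $\Str(A)$ over $K(\bar g)$. It is a scalar multiple of $g$, so \eqref{recover} also holds for $g'$. By \eqref{KJ}, this gives $k_1\subset K(\bar g)$. The image of $\bar z$ in ${\bf PGL}(J)$ is the class of $\varphi_b^{-1}\circ g'|_J$, which is defined over $K(\bar g)$. Hence $k_2\subset K(\bar g)$. Finally, $u$ is the unique scalar multiple of $s^{-1}g'$ that fixes $1$. So $k_3\subset K(\bar g)$, and the proof is complete.
\end{proof}

\section{The End of the Proof}

It remains to prove part (1) of the Theorem.

\begin{theorem}\label{thmStr}
The groups $\overline{\bG}$ and $\Str(A)$ are rational.
\end{theorem}

\begin{proof}
These groups do not change when $A$ is replaced by an isotope. By Theorem~\ref{cyclic} and the remark preceding it, we may therefore assume that $A$ contains a cyclic cubic \'etale subalgebra. Propositions~\ref{reduction} and~\ref{Pcyclic} then show that $\overline{\bG}$ is rational. By Hilbert's Theorem 90, $\Str(A)$ is birational to $\overline{\bG}\times\Gm$.
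\end{proof}

\begin{theorem}\label{thmG}
The group $\bG$ is birational to $\overline{\bG}$, and hence is rational.
\end{theorem}

\begin{proof}
Consider the rational map $\pi:g\mapsto\langle g(1)\rangle$ from $\Str(A)$ to the Grassmannian of $3$-dimensional subspaces of $A$. It is invariant under scalars, so it induces a rational map on $\overline{\bG}$. Since $\Str(A)=\Gm\cdot\bG$, it also restricts to a rational map on $\bG$, and the images of the three maps have the same closure. Let $k$ be the function field of this closure, and let $L\subset A_k$ be the corresponding cubic \'etale subalgebra. Put
\[
Y=\{g\in\Str(A)_k\mid g(1)\in L\},\qquad Y^1=Y\cap\bG_k .
\]
Since $\nu(g)=N(g(1))$, these are $\bH$-torsors over the tori $R_{L/k}(\Gm)$ and $R^{(1)}_{L/k}(\Gm)$ respectively. In particular they are integral. The generic fibres of $\pi$ on $\bG$ and on $\overline{\bG}$ are open in $Y^1$ and in $Y/\Gm$. Hence
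\[
K(\bG)=k(Y^1),\qquad K(\overline{\bG})=k(Y/\Gm).
\]

The subvariety $Y\subset\Str(A)_k$ is stable under left translation by $\bS^L$. So it is an $\bS^L$-torsor over $Z=\bS^L\backslash Y$. The torus $\bS^L$ is quasi-trivial, so this torsor has a section $z\mapsto g_z$ over a dense open subset $Z'\subset Z$. Replace $g_z$ by $\tau(g_z(1))^{-1}g_z$. By \eqref{tau} we then have $\nu(g_z)=1$.

The map $(t,z)\mapsto\tau(t)g_z$ identifies $R_{L/k}(\Gm)\times Z'$ with an open subset of $Y$. Under this identification, scalars act on the first factor, and $\nu$ becomes $N(t)$. Thus $Y^1$ and $Y/\Gm$ are birational over $k$ to
\[
R^{(1)}_{L/k}(\Gm)\times Z'\qquad\text{and}\qquad\bigl(R_{L/k}(\Gm)/\Gm\bigr)\times Z'
\]
respectively. Both tori have dimension $2$, so both are rational. Hence $K(\bG)\simeq K(\overline{\bG})$.
\end{proof}

\section{Applications}

In this section the field $K$ is arbitrary.

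\subsection{Groups of Type $\mathrm F_4$ and $\mathrm E_6$}

\begin{corollary}\label{F4E6}
Every simple $K$-group of type $\mathrm F_4$ is rational. So is every simple $K$-group of inner type $\mathrm E_6$ with trivial Tits algebras, whether simply connected or adjoint. In particular, these groups are $R$-trivial, and they satisfy weak approximation for every finite set of inequivalent absolute values of $K$.
\end{corollary}

\begin{proof}
These are the groups $\bH$, $\bG$ and $\overline{\bG}$ attached to Albert algebras over $K$. Apply Theorems~\ref{thmF4}, \ref{thmStr} and~\ref{thmG}. The last two properties hold for all rational groups.
\end{proof}

We make no claim about groups of type $\mathrm E_6$ that are outer or have nontrivial Tits algebras.

\subsection{Groups of Type $\mathrm D_4$}
In characteristic different from $2$ and $3$, the groups $\bG^L$ are exactly the simply connected groups of type $\mathrm D_4$ with trivial Tits algebras \cite[\S\S38, 44]{KMRT}. Theorem~\ref{thmD4} shows that all of them are rational, including the anisotropic ones of type ${}^3\mathrm D_4$ and ${}^6\mathrm D_4$. For the adjoint groups we obtain a weaker statement.

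\begin{corollary}
The adjoint group of $\bG^L$ is stably rational.
\end{corollary}

\begin{proof}
Over a finite field this group is quasi-split and adjoint, hence rational, so let $K$ be infinite. The group scheme $\bS^L\cap\bG^L$ is given by the equations $t_i^2=t_1t_2t_3$. It has order $4$ and is central in $\bG^L$, so it is the centre. Thus the adjoint group is $\bP^L/\bS^L$. By Hilbert's Theorem 90, it is stably birational to $\bP^L$, and hence to $\overline{\bP}{}^L$. Now apply Proposition~\ref{reduction} and Theorem~\ref{thmStr}.
\end{proof}

\subsection{Groups of Index $\mathrm E_{7,1}^{78}$ and $\mathrm E_{8,2}^{78}$}

\begin{corollary}
Every simple $K$-group of index $\mathrm E_{7,1}^{78}$ or $\mathrm E_{8,2}^{78}$ is rational.
\end{corollary}

\begin{proof}
Let ${\bf Q}$ be a maximal split torus of such a group, and let ${\bf C}$ be its centralizer. By the Bruhat decomposition, the group is birational to the product of ${\bf C}$ and an affine space. By Hilbert's Theorem 90, ${\bf C}$ is birational to ${\bf Q}\times({\bf C}/{\bf Q})$. The quotient ${\bf C}/{\bf Q}$ is a simple group isogenous to the semisimple anisotropic kernel. This kernel is of inner type $\mathrm E_6$ with trivial Tits algebras \cite{Ti}. So ${\bf C}/{\bf Q}$ is rational, by Corollary~\ref{F4E6}.
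\end{proof}

The Whitehead group of an isotropic, simply connected, absolutely simple group over an infinite field is its group of $R$-equivalence classes \cite[Th\'eor\`eme 7.2]{Gi}. The corollary therefore contains the Kneser--Tits theorem of \cite{ACP1,T1} for these two indices. By Weiss's appendix to \cite{ACP1}, it also contains the Tits--Weiss conjecture for Albert division algebras.

\end{document}
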